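\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thr}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[Transcendence of $p$-adic Limits]
{Transcendence of $p$-adic Limits of Weakly Holomorphic Modular Forms of Weight $3/2$ and Central Derivatives of $L$-functions}
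\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic limits of Fourier coefficients computed by Serre, and in half integral weight by Choi and Choie, receive no contribution from cusp forms. We study the contribution of a newform $g$ of weight $2$ and level $N$ to the $p$-adic limit of a weakly holomorphic form of weight $3/2$ with a pole of discriminant $\Delta$. For every prime $p\nmid N$, ordinary or not, we prove that this contribution is algebraic if and only if $L'(g\otimes\chi_\Delta,1)=0$. The transcendental contributions coming from different $\Delta$ are linearly independent over $\Qb$. This is a $p$-adic counterpart of the theorem of Bruinier and Ono on harmonic Maass forms. The proof applies Baker's method to crystalline periods of the third kind.
\end{abstract}

\subjclass[2020]{11F33, 11F37, 11G40, 11J81}
\keywords{modular forms, $p$-adic limit, Heegner divisors, transcendence}
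\maketitle

\section{\bf Introduction and Statement of Main Results}

For $p\le 7$, Serre \cite{S1} showed that the coefficients $a(p^n)$ of a modular form on $SL_2(\Z)$ have a $p$-adic limit which is determined by the constant term. Choi and Choie \cite{CC} proved that the corresponding limit is zero for certain weakly holomorphic forms of half integral weight. Their hypotheses force a space of cusp forms to vanish. When cusp forms are present, one obtains instead Hecke eigenforms multiplied by $p$-adic constants (see \cite{GKO} for integral weight and \cite{BGK} for half integral weight). The question is then what kind of numbers these constants are. We answer it in weight $3/2$, where it turns out to be a question about Heegner points.

Fix embeddings of $\Qb$ in $\C$ and in $\C_p$, and let $|\cdot|$ be the absolute value on $\C_p$ with $|p|=p^{-1}$. Let $g=\sum a(n)q^n$ be a newform of weight $2$ on $\Gamma_0(N)$, and let $\epsilon=\pm1$ be the sign in its functional equation. Write $e(x)=e^{2\pi ix}$. Let $\mathcal{M}_{3/2}(N,\epsilon)$ be the space of weakly holomorphic modular forms of weight $3/2$, with algebraic Fourier coefficients, for the Weil representation on $\C[\Z/2N\Z]$ given by
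\[
T\mathfrak e_r=e\Big(\frac{\epsilon r^2}{4N}\Big)\mathfrak e_r,\qquad
S\mathfrak e_r=\frac{e(-\epsilon/8)}{\sqrt{2N}}\sum_{s\ (2N)}e\Big(-\frac{\epsilon rs}{2N}\Big)\mathfrak e_s .
\]
Its elements have expansions
\[
f=\sum_{r\ (2N)}\ \sum_{d\equiv r^2\ (4N)}c_f(d,r)\,q^{\epsilon d/4N}\mathfrak e_r,\qquad c_f(d,-r)=-\epsilon\, c_f(d,r).
\]
For $\epsilon=-1$ these are the weakly holomorphic Jacobi forms of weight $2$ and index $N$. If moreover $N$ is prime, they correspond to the forms in Kohnen's plus space on $\Gamma_0(4N)$. For a prime $\ell\nmid 2N$, the Hecke operator is given by
\begin{equation}\label{hecke}
c_{f|T_\ell}(d,r)=c_f(\ell^2d,\ell r)+\Big(\frac d\ell\Big)c_f(d,r)+\ell\, c_f(d/\ell^2,r/\ell).
\end{equation}
To isolate $g$, we fix a polynomial $t$ in these operators, with algebraic coefficients, which acts on $S_2(\Gamma_0(N))$ as the projection onto $\C g$.

Call a fundamental discriminant \emph{admissible} if it is different from $1$, prime to $N$, and a square modulo $4N$. Fix an admissible $D$ of sign $\epsilon$ such that
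\[
L(g\otimes\chi_D,1)\neq0,
\]
and fix $r$ with $r^2\equiv D\pmod{4N}$. Such $D$ exist by \cite{FH}.

For a prime $p\nmid N$, the roots $\alpha,\bar\alpha$ of $X^2-a(p)X+p$ are distinct and not real \cite{CE}. Call a root $\alpha$ \emph{non-critical} if $|\alpha|>|p|$. If $g$ is ordinary at $p$, this singles out the unit root. Otherwise both roots are non-critical. Our first theorem defines the limits to be studied.

\begin{thm}\label{main1}
Let $f\in\mathcal{M}_{3/2}(N,\epsilon)$, let $p\nmid N$ be prime, and put
\[
u_n:=c_{f|t}(Dp^{2n},rp^n).
\]
There are unique constants $\gamma_\alpha(f)\in\C_p$ and a unique periodic sequence $\kappa(n)$ such that
\[
u_n=\kappa(n)+\sum_{\alpha\ \mathrm{non\text{-}critical}}\gamma_\alpha(f)\,\frac{\alpha-\chi_D(p)}{\alpha-\bar\alpha}\,\alpha^n+O(|p|^n).
\]
In particular, if $h$ is a period of $\kappa$ and $w_n:=u_{n+h}-u_n$, then
\[
\lim_{n\to\infty}\frac{w_{n+1}-\bar\alpha w_n}{\alpha^n}=(\alpha^h-1)(\alpha-\chi_D(p))\,\gamma_\alpha(f).
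\]
\end{thm}

Let $\Delta$ be an admissible discriminant of sign $-\epsilon$ which is prime to $D$. The sign of $g\otimes\chi_\Delta$ is $-1$. Choose $\rho$ with $\rho^2\equiv\Delta\pmod{4N}$, and let $f_\Delta$ denote \emph{any} form in $\mathcal{M}_{3/2}(N,\epsilon)$ with
\[
f_\Delta=q^{\epsilon\Delta/4N}(\mathfrak e_\rho-\epsilon\,\mathfrak e_{-\rho})+O(1).
\]
Such forms exist by \cite[Theorem 3.1]{B2} and \cite{Mc}, because the obstructions are theta series of weight $1/2$ supported on square discriminants \cite[Lemma 2.1]{BS}. The following theorem is our main result.

\begin{thm}\label{main2}
Let $p\nmid N$ be any prime and let $\alpha$ be a non-critical root.
\begin{enumerate}
\item The number $\gamma_\alpha(f_\Delta)$ is algebraic if and only if $L'(g\otimes\chi_\Delta,1)=0$. In that case it is the same algebraic number for all $p\nmid N$ and all $\alpha$.
\item If $\Delta_1,\dots,\Delta_m$ are distinct and $L'(g\otimes\chi_{\Delta_i},1)\ne0$ for each $i$, then
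\[
1,\ \gamma_\alpha(f_{\Delta_1}),\ \dots,\ \gamma_\alpha(f_{\Delta_m})
\]
are linearly independent over $\Qb$.
\end{enumerate}
\end{thm}

\begin{rem}
The model for Theorem \ref{main2} is the theorem of Bruinier and Ono \cite{BO}, which states that a coefficient of a harmonic Maass form of weight $1/2$ is algebraic exactly when a central derivative vanishes. We follow them in passing through differentials of the third kind and the Gross--Zagier formula. Their transcendence input is the work of Waldschmidt \cite{Wa} and Scholl \cite{Sc} on complex periods. Griffin \cite{Gr} has constructed $p$-adic analogues of harmonic Maass forms.

The $p$-adic analytic subgroup theorem (see \cite{FP}, and \cite{BSW} for its use on Heegner points) concerns logarithms of algebraic points in algebraic coordinates. It does not apply here, since $\gamma_\alpha(f)$ is a coordinate with respect to the eigenvectors of the crystalline Frobenius. Section 3 proves the statement that is needed instead.
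\end{rem}

\begin{rem}
Our method is confined to weight $3/2$. In higher weight, Heegner points are replaced by cycles of higher codimension, and there is no algebraic group on which to run the argument.
\end{rem}

\begin{ex}
Let $g$ belong to the curve $y^2+y=x^3-x$ of conductor $37$. Then $\epsilon=-1$, and we may take $D=-3$. According to the computations in \cite[\S8.3]{BO}, the central derivative is nonzero for $\Delta=28$ and zero for $\Delta=1489$. Thus $\gamma_\alpha(f_{28})$ is transcendental for every $p\neq37$, while the numbers $\gamma_\alpha(f_{1489})$ are all equal to one algebraic number.
\end{ex}

\section{\bf Applications: More Transcendental Limits}

We record the consequence for limits taken without normalization, and a companion statement in weight $2$.

\subsection{Limits in the Sense of Serre}
The following theorem shows that a single nonzero central derivative rules out a vanishing theorem of the kind proved in \cite{CC}.

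\begin{thm}\label{main3}
Suppose that $p\nmid N$ and $|a(p)|=1$. Let $f=\sum\lambda_if_{\Delta_i}$, with distinct $\Delta_i$ and nonzero algebraic $\lambda_i$. The limit
\[
c^*(m):=\lim_{n\to\infty}c_f\big(Dm^2p^{2\cdot n!},\,rmp^{n!}\big)
\]
exists for each $m\ge1$. If all $c^*(m)$ are algebraic, in particular if they are all zero, then $L'(g\otimes\chi_{\Delta_i},1)=0$ for every $i$.
\end{thm}

\begin{rem}
By \cite{FH}, infinitely many $\Delta$ have $L'(g\otimes\chi_\Delta,1)\neq0$. Hence the numbers $\gamma_\alpha(f_\Delta)$ span a $\Qb$-vector space of infinite dimension. For $g$ with rational coefficients, the preprint \cite{OA} shows that the mean analytic rank of the quadratic twists is $1/2$. Granting that result, $\gamma_\alpha(f_\Delta)$ is transcendental for all $\Delta$ outside a set of density zero.
\end{rem}

\subsection{Meromorphic Modular Forms of Weight Two}
The criterion is not special to Heegner points. Let $J$ be the Jacobian of $X_0(N)$, and let $\Phi=\sum_{n\geq0} b(n)q^n$ be a meromorphic modular form of weight $2$ on $\Gamma_0(N)$ with algebraic coefficients. Assume that the differential $\Phi\,dq/q$ has at most simple poles. Let
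\[
y_g(\Phi)\in J(\Qb)\otimes_{\Z}\Qb
\]
be the $g$-component of the class of its residue divisor. We let $\mathrm{Gal}(\Qb/\Q)$, and in particular complex conjugation $c$, act through the first factor.

\begin{thm}\label{main4}
Let $p\nmid N$, and suppose that $j$ is $p$-integral at each non-cuspidal pole of $\Phi\,dq/q$. Write $\Phi|t=\sum B(n)q^n$.
\begin{enumerate}
\item There are unique constants $\gamma_\alpha(\Phi)\in\C_p$ and a unique periodic sequence $\kappa(n)$ such that
\[
B(p^n)=\kappa(n)+\sum_{\alpha\ \mathrm{non\text{-}critical}}\gamma_\alpha(\Phi)\frac{\alpha^{n+1}}{\alpha-\bar\alpha}+O(|p|^n).
\]
\item If $y_g(\Phi)=0$, then $\gamma_\alpha(\Phi)$ is algebraic and independent of $p$ and $\alpha$.
\item If $y_g(\Phi)\neq0$ and $c\,y_g(\Phi)=\pm y_g(\Phi)$, then each $\gamma_\alpha(\Phi)$ is transcendental.
\end{enumerate}
\end{thm}

Section 3 contains the transcendence argument and makes no use of modular forms. Theorem \ref{main4} is deduced from it in Section 4, and the other theorems are proved in Section 5.

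\section{\bf Linear Relations among Crystalline Periods}

Let $K\subset\C_p$ be a finite extension of $\Q_p$, which we enlarge when necessary. Let $\cO$ be its ring of integers, $\mathfrak p$ its maximal ideal and $k$ its residue field. Let $\cO_C$ be the ring of integers of $\C_p$. A hat denotes $p$-adic completion. By a semi-abelian scheme we mean an extension of an abelian scheme by a split torus. Fix an abelian scheme $B$ over $\cO$, and let
\[
0\to V\to G\to B\to0
\]
be its universal vector extension. Its formation commutes with base change \cite{MM}.

\subsection{Lifting Homomorphisms}
Let $Y$ be either a semi-abelian scheme over $\cO$ or the group $G$. Put $Y^{\rm sa}=Y$ in the first case and $Y^{\rm sa}=B$ in the second. Let $\Lambda\subset\Lie Y$ be the inverse image of $p^2\Lie Y^{\rm sa}$.

For a flat, $p$-adically complete $\cO$-algebra $R$, the exponential identifies $\Lambda\otimes R$ with the kernel of $\widehat Y(R)\to Y^{\rm sa}(R/p^2R)$. A fixed power of $p$ kills the kernel of $Y^{\rm sa}(R/p^2R)\to Y^{\rm sa}(R/\mathfrak pR)$. We therefore have a functorial homomorphism
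\begin{equation}\label{log}
\log:\ker\big(\widehat Y(R)\to Y^{\rm sa}(R/\mathfrak pR)\big)\longrightarrow \Lie Y\otimes R[1/p],
\end{equation}
whose kernel is killed by that power of $p$. The next lemma is a form of the crystalline property of the universal extension \cite{MM}.

\begin{lem}\label{lift}
Reduction modulo $\mathfrak p$ gives an isomorphism
\[
\Hom(\widehat G,\widehat Y)\otimes\Q\ \cong\ \Hom(B_k,Y^{\rm sa}_k)\otimes\Q .
\]
\end{lem}

\begin{proof}
The map is defined because every homomorphism $V_k\to Y_k^{\rm sa}$ is zero.

A homomorphism $\widehat G\to\widehat{\mathbb G}_a$ is linear on $\widehat V$, since $\cO$ has characteristic $0$. The pushout of $\widehat G$ by this linear form splits, so the form is zero by universality. The homomorphism then factors through $\widehat B$ and is zero. If $F:\widehat G\to\widehat Y$ has zero reduction, we apply this to $\log\circ F$ and find that $F$ is torsion.

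Now let $\varphi:B_k\to Y_k^{\rm sa}$ be given. After multiplication by a power of $p$, it lifts to a homomorphism $\varphi'$ over $\cO/p^2$ \cite[Lemma 1.1.3]{K2}. For $R$ as above, put
\[
Y'(R)=\{(x,y)\in\widehat B(R)\times\widehat Y(R):\ \varphi'(x)=y\text{ in }Y^{\rm sa}(R/p^2R)\}.
\]
Since $Y$ is smooth, $Y'\to\widehat B$ has sections over affine open sets. Thus $Y'$ is an extension of $\widehat B$ by the vector group attached to $\Lambda$. Universality gives a homomorphism $\widehat G\to Y'$ over $\widehat B$, and its second component lifts $\varphi'$.
\end{proof}

We write $\tilde\varphi$ for the element corresponding to $\varphi$. For an invariant differential $\xi$ on $Y$, put $\varphi^*\xi:=\tilde\varphi^*\xi$. It lies in the space $H^1_{\rm dR}(B)\otimes\C_p$ of invariant differentials on $G$. This construction is additive in $\varphi$ and compatible with composition. For $Y=G$ it is the usual action of $\End(B_k)$ on crystalline cohomology \cite{MM}.

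\begin{thr}\label{subgroup}
Let $S$ be a semi-abelian variety over $\Qb$ which extends to a semi-abelian scheme $\cS$ over $\cO$. Let $\xi$ be an invariant differential on $S$ defined over $\Qb$, and let $\varphi:B_k\to\cS_k$ be a homomorphism with $\varphi^*\xi=0$. Then there is a connected algebraic subgroup $S'\subset S$ such that $\xi|_{S'}=0$ and $\Lie S'\otimes\C_p$ contains the image of $d\tilde\varphi$.
\end{thr}

The statement is modelled on W\"ustholz's theorem \cite{Wu}, and so is the passage to torsion points in the proof. Homomorphisms over $k$ take the place of complex periods, as in Andr\'e's theory of $p$-adic periods \cite{An,AF}. A different kind of $p$-adic period of $1$-motives is studied in \cite{MS}.

\subsection{A Schwarz Lemma}
Put $\cG=G(\cO_C)$ and $\cV=V(\cO_C)$. Let $G'$ be the pushout of $G$ by multiplication by $p$ on $V$. We identify the generic fibres of $G$ and $G'$, so that
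\[
\cG':=G'(\cO_C)=\cG+p^{-1}\cV .
\]
A line bundle on $\widehat G'$ has a natural norm at each point of $\cG'$, and its global sections have norm at most $1$. We use two known facts.

The first concerns the Tate module $T_pB$. Given $x=(x_n)\in T_pB$, lift $x_n$ to $\tilde x_n\in\cG$. Then $p^n\tilde x_n\in\cV$ is well defined modulo $p^n\cV$, and these classes determine an element $\theta(x)\in\cV$. The map $\theta$ is the Hodge--Tate map, and its image spans $V(\C_p)$ over $\C_p$ (Tate \cite{T}, Coleman \cite{Co}). By construction,
\begin{equation}\label{period}
\theta(T_pB)\subset p^n\cG\quad\text{for all }n .
\end{equation}

The second is Amice's theorem \cite{Am}: the polynomials $\lfloor i/p^n\rfloor!\binom xi$ are orthonormal for the supremum norm on $\Z_p+p^n\cO_C$. Put $X_n=(\Z_p+p^n\cO_C)^b$, where $b=\dim B$. Expanding in products of these polynomials, we see that a polynomial $\psi$ in $b$ variables of total degree less than $I$ satisfies
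\begin{equation}\label{amice}
\sup_{X_m}|\psi|\le p^{I/p^m}\sup_{X_n}|\psi|\qquad(0\le m\le n).
\end{equation}

\begin{prop}\label{schwarz}
Let $\cL$ be a line bundle on $\widehat G'$. There is a constant $c_0>0$ with the following property. Let $d,T$ be positive integers with $d\le c_0T$, and let $s\in H^0(\widehat G',\cL^d)$ vanish to order at least $T$ at the origin. Then
\[
\|s(z)\|\le\exp\big(-c_0T^{3/2}d^{-1/2}\big)
\]
for every torsion point $z\in\cG$ of order prime to $p$.
\end{prop}

\begin{proof}
Since $G'_k\to B_k$ is a bundle of affine spaces, the reduction of $\cL$ comes from a unique line bundle $\cL_0$ on $B_k$. Fix a projective embedding of $B_k$, and let $C\ge1$ bound the degree of $\cL_0$. Let $n$ be the largest integer with
\[
Cp^{2n}d\le T/2 .
\]
It is as large as we wish when $c_0$ is small. Put
\[
M=\sup_{p^n\cG}\|s\|,\qquad M'=\sup_{p^n\cG'}\|s\| .
\]
Since $z\in p^n\cG$, it suffices to bound $M$. We do this by comparing $M$ and $M'$ in two ways.

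{\bf i)} We claim that
\begin{equation}\label{first}
M\le p^{-T/2}M' .
\end{equation}
Let $s'=[p^n]^*s$, which we may assume to be nonzero. Over a small affine open set $U\subset\widehat B$, trivialize the $V$-torsor $G$ and the bundle $[p^n]^*\cL^d$. Then
\[
s'=\sum_\nu s_\nu v^\nu,\qquad s_\nu\in\cO(U)[1/p],
\]
where $v$ denotes coordinates on $V$, and the series converges for $|v|\le p$. For $1\le\varrho\le p$ put $\|s'\|_\varrho=\max_\nu|s_\nu|\varrho^{\deg\nu}$, where $|s_\nu|$ is the supremum norm.

A change of trivialization translates $v$ by integral functions. It also multiplies $s'$ by a unit of the form $u(1+w)$, with $u\in\cO(U)^\times$ and $\|w\|_p<1$. As $B_k$ is integral, $\|s'\|_\varrho$ is independent of all choices. Therefore $\|s'\|_1=M$ and $\|s'\|_p=M'$.

Take $\varrho\in(1,p)$ outside $p^{\Q}$. The terms at which the maximum is attained have a common degree $e$ and a common norm $|s_\nu|=|\lambda|$, with $\lambda\in K$. For $\deg\nu=e$, the reduction of $s_\nu/\lambda$ is unaffected by the translations and by the factors $1+w$. These reductions therefore glue to global sections of $[p^n]^*\cL_0^d$ on $B_k$, at least one of which is nonzero. By hypothesis it vanishes to order at least $T-e$ at the origin.

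The multiplicity of a point on an effective divisor is at most the degree of the divisor, and $[p^n]^*\cL_0$ is numerically equivalent to $\cL_0^{p^{2n}}$. Hence $T-e\le Cp^{2n}d$, and so $e\ge T/2$. Thus every slope of the piecewise linear function $\log\varrho\mapsto\log\|s'\|_\varrho$ is at least $T/2$. This proves \eqref{first}.

{\bf ii)} Choose $e_1,\dots,e_b\in\theta(T_pB)$ forming a basis of $V(\C_p)$, and choose an integer $a\ge0$ with $p^a\cV\subset\sum\cO_Ce_i$. Put
\[
m=n-1-a,\qquad I=\lfloor Tp^m/4\rfloor ,
\]
where we may assume that $m\geq 0$. For $z_0\in p^n\cG$, trivialize $\cL$ along the fibre through $z_0$ and set
\[
\psi(x_1,\dots,x_b)=s\Big(z_0+\sum x_ie_i\Big).
\]
This power series is bounded by $1$ for $|x_i|\le p$. On the unit polydisc it therefore differs by at most $p^{-I}$ from its truncation to degrees less than $I$.

By \eqref{period} we have $|\psi|\le M$ on $X_n$. Applying \eqref{amice} to the truncation gives $|\psi|\le p^{T/4}\max(M,p^{-I})$ on $X_m$. Now $p^n\cG'=p^n\cG+p^{n-1}\cV$ and $p^{n-1}\cV\subset\sum p^m\cO_Ce_i$. Letting $z_0$ vary, we obtain
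\[
M'\le p^{T/4}\max(M,p^{-I}).
\]
Together with \eqref{first}, this forces $M\le p^{-I}$. Since $p^m\gg(T/d)^{1/2}$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{subgroup}}
We need the following case of Philippon's zero estimate.

\begin{thr}[{\cite[Th\'eor\`eme 2.1]{P}}]\label{zero}
Let $S\subset\mathbb P^r$ be a connected commutative algebraic group of dimension $\delta$ over $\C$. There is a constant $C_0$ with the following property. Let $W\subset\Lie S$ be a subspace and $\Sigma\subset S$ a finite subgroup. Suppose that a form of degree $d$, not identically zero on $S$, vanishes to order greater than $\delta T'$ along $W$ at each point of $\Sigma$. Then there is a connected algebraic subgroup $S'\neq S$ such that
\[
\binom{T'+\sigma}{\sigma}\cdot\#\big((\Sigma+S')/S'\big)\le C_0\,d^{\,\delta-\dim S'},
\qquad \sigma=\dim W/(W\cap\Lie S').
\]
\end{thr}

\begin{proof}[Proof of Theorem \ref{subgroup}]
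Divide $S$ by the largest connected subgroup on which $\xi$ vanishes. The quotient again has good reduction, and the quotient map extends over $\cO$. We may thus assume that $\xi$ vanishes on no nonzero connected subgroup, and we must show that $d\tilde\varphi=0$.

Put $\delta=\dim S$ and $W=\ker\xi\subset\Lie S$. The image of $d\tilde\varphi$ lies in $W\otimes\C_p$, so we may assume that $\delta\ge2$. Suppose that $d\tilde\varphi\neq0$, so that $\varphi\ne0$. Multiplication by $p$ on $G$ factors through $G'$. After replacing $\varphi$ by a multiple, we may therefore assume that $\tilde\varphi$ is a homomorphism and extends to $\widehat G'\to\widehat{\cS}$.

Embed $S$ in a projective space over a number field, with coordinates $X_0,\dots,X_r$ and $X_0(0)\neq0$. Since $\cS$ is regular, $\cO(1)$ extends to a line bundle on $\cS$, and after scaling the $X_i$ are sections of it. Let $\cL$ be its pullback to $\widehat G'$.

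{\bf i)} \emph{The auxiliary polynomial.} Choose an algebraic basis $\partial_1,\dots,\partial_{\delta-1}$ of $W$. Let $Y(w)=(1,Y_1(w),\dots,Y_r(w))$ be the coordinates of the formal point $\exp(\sum w_j\partial_j)$. The $\partial_j$ preserve the coordinate ring of an affine neighbourhood of $0$. By Leibniz's rule, the derivatives of order $O(T)$ at $w=0$ of the monomials of degree $O(T)$ in $Y(w)$ lie in a fixed number field, and their conjugates and a common denominator are bounded by $\exp O(T\log T)$.

Let $d$ be large and put $T=\lfloor c_1d^{\delta/(\delta-1)}\rfloor$, where $c_1>0$ is a small constant. The forms of degree $d$ span a space of dimension $\gg d^\delta$ on $S$. Vanishing to order $2T$ along $W$ at $0$ imposes at most $(2T)^{\delta-1}$ conditions. Siegel's lemma gives a form $P$ of degree $d$, not identically zero on $S$, which satisfies these conditions. Its coefficients are integers of a fixed number field, with conjugates bounded by $\exp O(T\log T)$.

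{\bf ii)} \emph{Extrapolation.} Fix a large prime $\ell$ and put $\Sigma=\tilde\varphi(\cG[\ell])$. This is a finite subgroup of $S(\Qb)$. Reduction identifies $\cG[\ell]$ with $B(\bar k)[\ell]$, and $\varphi\neq0$. Hence $\#\Sigma\ge\ell$ when $\ell$ is large. In this step the implied constants may depend on $\ell$, but not on $d$.

Choose a system $\mathbf A(X,Y)$ of bihomogeneous polynomials over $\Qb$ which represents addition on a neighbourhood of $\Sigma\times\{0\}$. Let $a\geq1$ be its degree in $X$. Following the device of Baker, Coates and Anderson, put
\[
P_\tau(X)=\partial_w^\tau P\big(\mathbf A(X,Y(w))\big)\Big|_{w=0}\qquad(\deg\tau<T).
\]
The form $P_\tau$ has degree $ad$. Its coefficients have conjugates and a common denominator bounded by $\exp O(T\log T)$.

The series $P(\mathbf A(Y(w'),Y(w)))$ is a unit times $P(Y(w+w'))$. So $P_\tau$ vanishes to order at least $T$ along $W$ at $0$. As the image of $d\tilde\varphi$ lies in $W\otimes\C_p$, the section $\tilde\varphi^*P_\tau$ of $\cL^{ad}\otimes\Q$ vanishes to order at least $T$ at the origin. Fix algebraic coordinates for each $z\in\Sigma$. Proposition \ref{schwarz} gives
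\[
\log|P_\tau(z)|\le O(T\log T)-c_0T\big(T/(ad)\big)^{1/2}.
\]
If $P_\tau(z)\neq0$, the product formula gives $\log|P_\tau(z)|\ge-O(T\log T)$. Since $T/d\gg d^{1/(\delta-1)}$, this is impossible for large $d$. Hence all the numbers $P_\tau(z)$ are zero. In other words, $P$ vanishes to order at least $T$ along $W$ at every point of $\Sigma$.

{\bf iii)} \emph{Conclusion.} Apply Theorem \ref{zero} with $T'=\lfloor(T-1)/\delta\rfloor$. The resulting subgroup $S'$ is defined over $\Qb$, as is every connected subgroup of $S$.

If $S'\neq0$, then $\xi|_{S'}\neq0$, and so $\sigma=\delta-\dim S'\ge1$. The estimate gives $T\ll d$, which is false for large $d$. If $S'=0$, then $\sigma=\delta-1$ and the estimate gives $\ell\,T^{\delta-1}\ll d^{\delta}$, with a constant independent of $\ell$. Since $c_1$ is also independent of $\ell$, this is false when $\ell$ has been chosen large enough.
\end{proof}

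\section{\bf Proof of Theorem \ref{main4}}

We apply Section 3 with $B=J$, which has good reduction at $p$. Let $\bT\subset\End(J)$ be the ring generated by the $T_\ell$ with $\ell\nmid 2N$. The image of $t$ in $\bT\otimes\Qb$ is the idempotent $e_g$ attached to $g$. Let $\pi$ be the Frobenius endomorphism of $J_{\mathbb F_p}$, and put $\bH=H^1_{\rm dR}(J)\otimes\C_p$.

The operator $\pi^*$ on $\bH$ is semisimple. The space $e_g\bH$ has dimension $2$ and contains the class $\omega_g$ of $g\,dq/q$. By the Eichler--Shimura relation and \cite{KM}, the characteristic polynomial of $\pi^*$ on $e_g\bH$ is $X^2-a(p)X+p$.

\subsection{Expansions at the Cusp}
Reading cohomology classes from their expansions is an idea of Katz \cite{K1}. We consider series $\sum b(n)q^n$ with bounded coefficients in $\C_p$, and we identify such a series with the differential $\sum b(n)q^n\,dq/q$. Define two spaces $\mathcal N\subset\mathcal R$ by conditions on the coefficients with $n\ge1$:
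\begin{align*}
\mathcal N&:\quad b(n)=O(|n|),\\
\mathcal R&:\quad b(p^hn)-b(n)=O(|n|)\ \text{ for some }h\ge1 .
\end{align*}
Both are stable under the weight $2$ operators $T_\ell:b(n)\mapsto b(\ell n)+\ell b(n/\ell)$, including the case $\ell=p$. For a series in $\mathcal R$ and fixed $m$, the sequence $b(mp^n)$ is periodic in $n$ up to an error $O(|p|^n)$.

The space $\mathcal N$ contains the differentials of all bounded series. So \eqref{log} has the following consequence for an invariant differential $\xi$ on $Y$:
\begin{equation}\label{dep}
\begin{gathered}
\text{for $y\in Y(\cO[[q]])$, the class of $y^*\xi$ modulo $\mathcal N$ depends}\\
\text{only on the image of $y$ in $Y^{\rm sa}(k[[q]])$.}
\end{gathered}
\end{equation}
If $u\in\cO[[q]]^\times$ and $Q=\#k$, then $u(q^Q)\equiv u(q)^Q\pmod{\mathfrak p}$. Taking $Y=\mathbb G_m$ in \eqref{dep}, we get
\begin{equation}\label{dlog}
du/u\in\mathcal R .
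\end{equation}

Let $\iota\in J(\Z_p[[q]])$ be the expansion at $\infty$ of the map $x\mapsto(x)-(\infty)$, and lift it to $\tilde\iota\in G(\Z_p[[q]])$. For $\eta\in\bH$, let $E(\eta)$ be the class of $\tilde\iota^*\eta$ modulo $\mathcal N$. In particular $E(\omega_g)=g$. We have
\[
T_\ell\,\iota(q)=\iota(q^\ell)+\sum_{\zeta^\ell=1}\iota(\zeta q^{1/\ell}),\qquad
\pi\,\iota(q)=\iota(q^p)\ \text{ modulo }p .
\]
By \eqref{dep}, used also for the variable $q^{1/\ell}$, it follows that
\begin{equation}\label{equiv}
E(T_\ell^*\eta)=E(\eta)|T_\ell,\qquad E(\pi^*\eta)(q)=p\,E(\eta)(q^p).
\end{equation}

Suppose that $\pi^*\eta=(p/\alpha)\eta$, and represent $E(\eta)$ by $\sum b(n)q^n$. Then \eqref{equiv} gives $b(pn)=\alpha b(n)+O(|n|)$. For fixed $m$ we deduce that
\begin{equation}\label{asym}
b(mp^n)=\begin{cases}C_m\alpha^n+O(|p|^n)&\text{if }|\alpha|>|p|,\\ O(|p|^n)&\text{if }|\alpha|=|p|,\end{cases}
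\end{equation}
where $C_m$ is a constant.

\subsection{Proof of Parts (1) and (2)}
Subtracting a multiple of $dj/j$, we may assume that $\omega=\Phi\,dq/q$ is regular at $\infty$. This does not alter the class $y\in J(\Qb)\otimes\Qb$ of the residue divisor. By \eqref{dlog}, it does not alter $\Phi$ modulo $\mathcal R$. The differential $\omega$ now has no pole in the residue disc of $\infty$.

We use the following notation. Let $\xi$ be an invariant differential on a semi-abelian variety over $\Qb$ with abelian quotient $A$. Its restriction to the maximal torus is a $\Qb$-linear combination of logarithmic differentials of characters, and each character determines a class in $\Pic^0(A)$. This defines
\[
[\xi]\in\Pic^0(A)(\Qb)\otimes\Qb .
\]
The class $[\xi]$ is linear in $\xi$ and compatible with pullback by homomorphisms. We identify $\Pic^0(J)$ with $J$. This respects the action of $\bT$, since the $T_\ell$ are self-adjoint.

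Write the residue divisor of $\omega$ as a $\Qb$-linear combination of integral divisors $y_1,\dots,y_m$ of degree $0$ supported on the poles. Let $S$ be the corresponding extension of $J$ by $\mathbb G_m^m$. By the theory of generalized Jacobians \cite{S2}, the map $x\mapsto(x)-(\infty)$ lifts, away from the poles, to a map $\iota_S$ into $S$ with $\iota_S(\infty)=0$. Moreover, there is an invariant differential $\xi$ on $S$, defined over $\Qb$, such that
\[
\iota_S^*\xi=\omega,\qquad[\xi]=\pm y .
\]

The group $S$ extends to a semi-abelian scheme $\cS$ over $\cO$. The pullback of its $i$-th $\mathbb G_m$-torsor to the smooth model of $X_0(N)$ is the torsor attached to the closure of $\pm y_i$. This closure does not meet the section $\infty$, and $\iota_S(\infty)=0$. Hence $\iota_S\in\cS(\cO[[q]])$.

Since $J(k)$ is finite, there are an integer $M\ge1$ and a homomorphism $s:J_k\to\cS_k$ whose composite with the projection to $J_k$ is multiplication by $M$. Put
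\[
\eta:=M^{-1}s^*\xi\in\bH .
\]
Modulo $\mathfrak p$, the point $M\iota_S-s\iota$ lies in the torus, so it is the reduction of a point of $(\cO[[q]]^\times)^m$. By \eqref{dep}, \eqref{dlog} and \eqref{equiv},
\begin{equation}\label{decomp}
\Phi\equiv E(\eta),\qquad \Phi|t\equiv\Phi|t^2\equiv E(e_g\eta)\pmod{\mathcal R}.
\end{equation}

For each root $\alpha$, let $\eta_\alpha$ and $\omega_\alpha$ be the components of $e_g\eta$ and $\omega_g$ on the line in $e_g\bH$ where $\pi^*=p/\alpha=\bar\alpha$. Since
\[
a(p^n)=\frac{\alpha^{n+1}-\bar\alpha^{n+1}}{\alpha-\bar\alpha},
\]
formula \eqref{asym} shows that $\omega_\alpha\ne0$ when $\alpha$ is non-critical. Define $\gamma_\alpha(\Phi)$ by
\begin{equation}\label{gamma}
\eta_\alpha=\gamma_\alpha(\Phi)\,\omega_\alpha .
\end{equation}
The expansion in (1) now follows from \eqref{asym} and \eqref{decomp}. It is unique, because a polynomial in the shift $n\mapsto n+1$ isolates each term $\alpha^n$. This proves (1).

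Suppose that $y_g(\Phi)=0$. The residue divisor of $(\Phi|t)\,dq/q$ then has class zero. Hence
\[
(\Phi|t)\frac{dq}q=\sum\lambda_i\frac{dh_i}{h_i}+\Phi_1\frac{dq}q ,
\]
where $\lambda_i\in\Qb$, the $h_i$ are rational functions over $\Qb$ whose divisors are supported on the poles of the left side, and $\Phi_1$ is a cusp form with algebraic coefficients. These choices do not involve $p$.

The series $\Phi|t$ has bounded coefficients, so it has no pole in the residue disc of $\infty$. Each $h_i$ is therefore a constant times a unit of $\cO[[q]]$. Write $\Phi_1|t=\gamma g$, where $\gamma\in\Qb$. By \eqref{dlog} and \eqref{decomp},
\[
\Phi|t\equiv\Phi|t^2\equiv\gamma g\pmod{\mathcal R}.
\]
Uniqueness in (1) gives $\gamma_\alpha(\Phi)=\gamma$. This proves (2). \qed

\subsection{Proof of Part (3)}
Assume that $c\,y_g(\Phi)=\pm y_g(\Phi)$ and that $\gamma_\alpha(\Phi)$ is algebraic. We show that $y_g(\Phi)=0$.

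Subtract from $\xi$ the pullback of $\gamma_\alpha(\Phi)\omega_g$ to $S$. The new $\xi$ is still defined over $\Qb$, and $[\xi]$ is unchanged. By \eqref{gamma} we now have $\eta_\alpha=0$, that is,
\begin{equation}\label{relation}
(\pi^*-\alpha)\,e_g\,s^*\xi=0 .
\end{equation}
We first put this relation in the form required by Theorem \ref{subgroup}.

Let $t_0\in\bT$ be a nonzero integer multiple of the sum of the conjugates of $e_g$, and let $A=t_0J$. The abelian variety $A$ is defined over $\Q$. The ring $\bT$ acts on it through the totally real Hecke field $K_g$, and $\dim A=[K_g:\Q]$. The dimension of any abelian variety on which $K_g$ acts is divisible by $[K_g:\Q]$. Therefore
\begin{equation}\label{simple}
\text{the only $\bT$-stable abelian subvarieties of $A_{\Qb}$ are $0$ and $A$.}
\end{equation}
Write $e_g=\sum_{j=1}^n\mu_jt_jt_0$ with $\mu_j\in\Qb$ and $t_j\in\bT$. Define
\begin{align*}
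\psi&=(t_0,\pi t_0):J_k\to(A\times A)_k,\\
u&:A\times A\to J^{2n},\qquad(x,x')\mapsto(t_jx,t_jx')_{j},\\
\varphi&=(s\times\dots\times s)\circ u\circ\psi:J_k\to\cS_k^{2n}.
\end{align*}
Let $\mathrm{pr}_j$ and $\mathrm{pr}'_j$ be the two projections of $S^{2n}$ onto $S$ belonging to the index $j$, and put
\[
\Xi=\sum_j\mu_j\big((\mathrm{pr}'_j)^*\xi-\alpha\,\mathrm{pr}_j^*\xi\big).
\]
Then \eqref{relation} says that $\varphi^*\Xi=0$. Theorem \ref{subgroup} gives a connected subgroup $S'\subset S^{2n}$ on which $\Xi$ vanishes and whose Lie algebra contains the image of $d\tilde\varphi$. In particular, $[\Xi]$ restricts to zero on the image $A'$ of $S'$ in $J^{2n}$.

Let $Z$ be the smallest abelian subvariety of $A\times A$ over $\Qb$ whose Lie algebra, over $\C_p$, contains the image of $d\tilde\psi$. It projects onto the first factor. By minimality, $Z$ is $\bT$-stable and $u(Z)\subset A'$. Put
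\[
y'=\sum_j\mu_j\,(t_j^*y)|_A\in\Pic^0(A)(\Qb)\otimes\Qb,\qquad\text{so that}\quad t_0^*y'=y_g(\Phi).
\]
Up to sign, $u^*[\Xi]$ is the class $(-\alpha y',y')$ on $A\times A$. Hence this class restricts to zero on $Z$.

Pullback by the surjection $t_0:J\to A$ is injective on $\Pic^0\otimes\Qb$, so $cy'=\pm y'$. Recall that $c$ acts on points and not on coefficients. It follows that $(-\alpha y',y')$ also restricts to zero on $cZ$, and therefore on
\[
Z':=Z+cZ .
\]
By \eqref{simple}, the intersection $Z'\cap(0\times A)$ is either finite or equal to $0\times A$.

Suppose that it is finite. Then $Z'$ is the graph of an element $v\in\End(A_{\Qb})\otimes\Q$ which commutes with $K_g$ and is fixed by $c$. So $v$ preserves the part of $H_1(A(\C),\Q)$ fixed by complex conjugation. This part is a line over $K_g$, and $v$ acts on it by some $v_0\in K_g$. The element $v-v_0$ is not invertible, so it is zero by \eqref{simple}.

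Since $\Lie Z'\otimes\C_p$ contains the image of $d\tilde\psi$, the lifts of $\pi t_0$ and $v_0t_0$ have the same differential. Hence $\pi t_0=v_0t_0$ by Lemma \ref{lift}. Then $\pi^*$ acts on $e_g\bH$ by a real scalar. This is impossible, since its eigenvalues are $\alpha$ and $\bar\alpha$.

Thus $Z'$ contains $0\times A$. Restricting $(-\alpha y',y')$ to $0\times A$ gives $y'=0$, and so $y_g(\Phi)=0$. \qed

\section{\bf Proofs of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

We pass to weight $2$ by the Shimura lift, as extended by Borcherds to weakly holomorphic forms. For $s^2\equiv\Delta D\pmod{4N}$, define the twisted Heegner divisor
\[
Z_\Delta(s)=\sum_Q\chi_D(Q)\,(x_Q).
\]
Here $Q=[Na,b,c]$ runs over the $\Gamma_0(N)$-classes of positive definite forms of discriminant $\Delta D$ with $b\equiv s\pmod{2N}$. The point $x_Q\in X_0(N)$ is given by the root of $Q$ in the upper half plane, and $\chi_D(Q)$ is the genus character \cite[\S I.2]{GKZ}. This character is nontrivial because $D,\Delta\neq1$, so $Z_\Delta(s)$ has degree $0$.

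\begin{thr}[{\cite[Theorem 14.3]{B1}, \cite[\S3]{AE}}]\label{shimura}
For $f\in\mathcal{M}_{3/2}(N,\epsilon)$ and $n\geq1$, put
\[
b(n)=\sum_{d\mid n}\chi_D(d)\,c_f(Dn^2/d^2,\,rn/d).
\]
For a suitable constant $b(0)$, the series $\Phi_f=\sum b(n)q^n$ is a meromorphic modular form of weight $2$ on $\Gamma_0(N)$. The differential $\Phi_f\,dq/q$ has at most simple poles, located at cusps and CM points. For $f=f_\Delta$, the non-cuspidal part of its residue divisor is a nonzero multiple of
\[
Z_\Delta(r\rho)-\epsilon Z_\Delta(-r\rho).
\]
\end{thr}

This is Borcherds' theorem with $m^+=1$, for the lattice of signature $(2,1)$ attached to $\Gamma_0(N)$ and rescaled by $D$. Its input is the twist of $f$ by the genus character, constructed in \cite{AE}. The condition on constant terms in the case $m^+=1$ is automatic, since the input is odd on the discriminant group.

The constant $b(0)$ is algebraic. Indeed, for $\sigma\in\mathrm{Aut}(\C/\Qb)$ the difference $\Phi_f^\sigma-\Phi_f$ is a constant and is modular of weight $2$, so it is zero. Since singular moduli are algebraic integers, Theorem \ref{main4} applies to $\Phi_f$ for every $p\nmid N$.

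\subsection{Proof of Theorem \ref{main1}}
As for holomorphic forms, \eqref{hecke} implies that $\Phi_{f|t}$ and $\Phi_f|t=\sum B(n)q^n$ have the same coefficients for $n\ge1$. Hence
\[
u_n=B(p^n)-\chi_D(p)B(p^{n-1})\qquad(n\ge1).
\]
Theorem \ref{main4}(1) gives the stated expansion, with $\gamma_\alpha(f)=\gamma_\alpha(\Phi_f)$. The limit formula follows from the expansion. It also proves uniqueness, because $\alpha$ is neither zero nor a root of unity. \qed

\subsection{Proof of Theorem \ref{main2}}
Put $z_\Delta=e_gZ_\Delta(r\rho)\in J(\Qb)\otimes\Qb$. The Fricke involution and complex conjugation both send $Z_\Delta(s)$ to $Z_\Delta(-s)$. The Fricke involution acts on the $g$-component by $-\epsilon$. Cuspidal divisors of degree $0$ are torsion by the Manin--Drinfeld theorem. It follows from Theorem \ref{shimura} that $y_g(\Phi_{f_\Delta})$ is a nonzero algebraic multiple of $z_\Delta$, and that
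\begin{equation}\label{conj}
c\,z_\Delta=-\epsilon\, z_\Delta=\mathrm{sgn}(\Delta)\,z_\Delta .
\end{equation}

The discriminant $\Delta D$ is fundamental, and every prime factor of $N$ splits in $\Q(\sqrt{\Delta D})$. Up to sign, $Z_\Delta(r\rho)$ is the sum of the conjugates of a Heegner point over this field, weighted by the genus character $\chi$. By \eqref{conj}, the group $\mathrm{Gal}(\Qb/\Q)$ therefore acts on $z_\Delta$ through $\chi_\Delta$.

The Rankin $L$-function of $g$ and $\chi$ is $L(g\otimes\chi_\Delta,s)L(g\otimes\chi_D,s)$. The Gross--Zagier formula (\cite[Theorem I.6.3]{GZ}, and \cite[Theorem 1.1]{CST} for even discriminants) states that the N\'eron--Tate height of $z_\Delta$ is a nonzero multiple of
\[
L'(g\otimes\chi_\Delta,1)\,L(g\otimes\chi_D,1).
\]
By our choice of $D$, we have $z_\Delta=0$ if and only if $L'(g\otimes\chi_\Delta,1)=0$. Part (1) now follows from \eqref{conj} and Theorem \ref{main4}.

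For part (2), let $f=\sum\lambda_if_{\Delta_i}$ with algebraic $\lambda_i$, not all zero. The $z_{\Delta_i}$ are nonzero and belong to distinct characters of the Galois group, so $y_g(\Phi_f)\neq0$. By \eqref{conj} we have $c\,y_g(\Phi_f)=-\epsilon\,y_g(\Phi_f)$. Theorem \ref{main4}(3) shows that $\gamma_\alpha(f)=\sum\lambda_i\gamma_\alpha(f_{\Delta_i})$ is transcendental. \qed

\subsection{Proof of Theorem \ref{main3}}
Decompose the class $\eta$ attached to $\Phi_f$ into eigenvectors of $\pi^*$. By \eqref{asym} and \eqref{decomp}, for fixed $m$ the sequence $b(mp^n)$ is the sum of a periodic sequence, finitely many terms $C\beta^n$ with $\beta$ an algebraic integer, and an error $O(|p|^n)$. By M\"obius inversion, the same holds for $c_f(Dm^2p^{2n},rmp^n)$. Since $\beta^{n!}$ tends to $0$ or $1$, the limits $c^*(m)$ exist.

Suppose that they are all algebraic, and fix a large integer $j$. By \eqref{hecke}, the number $u_{j+n!}$ is a finite linear combination of the numbers $c_f(Dm^2p^{2\cdot n!},rmp^{n!})$, with algebraic coefficients independent of $n$. Let $\alpha$ be the unit root. Letting $n\to\infty$ in Theorem \ref{main1}, we find that
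\[
\kappa(j)+\gamma_\alpha(f)\,\frac{\alpha-\chi_D(p)}{\alpha-\bar\alpha}\,\alpha^j\in\Qb .
\]
Comparing $j$ with $j+h$ shows that $\gamma_\alpha(f)$ is algebraic. By the two parts of Theorem \ref{main2}, this forces $L'(g\otimes\chi_{\Delta_i},1)=0$ for every $i$. \qed

\end{document}
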